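\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}\newcommand{\kk}{\Bbbk}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sG}{\mathsf G}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\oU}{U}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ind}{Ind}
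\DeclareMathOperator{\RE}{Re}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Algebraicity of local periods]{Algebraicity of Bessel and
Fourier--Jacobi periods: the Archimedean case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ichino--Ikeda integrals of tempered representations of real
unitary and orthogonal groups are algebraic multiples of an explicit product
of gamma values. For discrete series they are algebraic up to a fixed power of
$\pi$, as Harris conjectured for unitary groups. The same holds for
Fourier--Jacobi periods of discrete series of unitary and metaplectic groups.
\end{abstract}

\maketitle

\section{Introduction and the main results}

The multiplicity one theorems of Sun--Zhu \cite{SZ}, extended to all Bessel
models by Jiang--Sun--Zhu \cite{JSZ} and to all Fourier--Jacobi models by
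Liu--Sun \cite{LS}, are the archimedean input that makes a global period factor
into local functionals. Ichino and Ikeda \cite{II} normalized the local factors
as integrals of matrix coefficients, and predicted that the remaining constant
is given by a central $L$-value. For unitary groups this is now known
(\cite{BLZZ,BCZ,BLX}). To draw arithmetic conclusions, one must know what kind
of numbers the archimedean integrals are, and uniqueness does not tell us this.
Harris \cite{Ha} conjectured that for discrete series of unitary groups they
are algebraic. A form of his conjecture is a hypothesis in the work of
Grobner--Harris--Lin \cite{GHL} on Deligne's conjecture. In this article we
determine these integrals up to algebraic factors, for all tempered
representations.

Let $G$ be $\oU(p,q)$ or $\SO(p,q)$, with its standard $\QQ$-structure and
maximal compact subgroup $K$. Let $H$ be the stabilizer of a vector of the
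standard basis. Write $\rk$ for the absolute rank, put $\delta_G:=\rk G-\rk K$,
and define $\delta_H$ likewise. Every group $S$ below carries the Haar measure
\[
 \pi^{-\dim S/2}\,|\omega_S|,
\]
where $\omega_S$ is a nonzero invariant form of top degree defined over $\QQ$.

Let $\kk\subset\CC$ be an algebraically closed field. A $K$-finite matrix
coefficient $m$ is called \emph{$\kk$-rational} if, for every
$D\in\oU(\fg_\QQ)$, the regular function $(Dm)|_K$ is defined over $\kk$.
Finally, write each archimedean $L$-factor $L(s,\cdot)$ as a product of terms
$\pi^{-(s+b)/2}\Gamma(\frac{s+b}2)$, and let $\Gamma(s,\cdot)$ be the same
product without the powers of $\pi$.

\begin{introtheorem}\label{A}
Let $\tau$ and $\sigma$ be irreducible tempered representations of $G$ and $H$
whose infinitesimal characters are defined over $\kk$. Put
\[
 \Omega(\tau,\sigma):=\pi^{(\delta_G-\delta_H)/2}\,
 \frac{\Gamma(\frac12,\tau\times\sigma)}
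 {\Gamma(1,\tau,\Ad)\,\Gamma(1,\sigma,\Ad)}.
\]
Then all $\kk$-rational matrix coefficients $m_\tau$ of $\tau$ and $m_\sigma$
of $\sigma$ satisfy
\[
 \int_H m_\tau(h)\,m_\sigma(h)\rd h\ \in\ \kk\cdot\Omega(\tau,\sigma).
\]
\end{introtheorem}

\begin{introcor}\label{B}
If $\tau$ and $\sigma$ are discrete series and $m_\tau,m_\sigma$ are
$\Qb$-rational, then $\int_H m_\tau m_\sigma\rd h\in\pi^{\rk H/2}\,\Qb$.
\end{introcor}

For unitary groups this is Harris's conjecture with coefficients in $\Qb$.
Formal degrees of $H$ lie in $\pi^{-\rk H/2}\Qb$. Hence the corollary says that
the orthogonal projection of $\tau$ onto any discrete series isotypic component
of $\tau|_H$ has algebraic matrix entries. We also obtain the following
Fourier--Jacobi counterpart.

\begin{introtheorem}\label{C}
Let $S$ be $\oU(p,q)$ with $p+q=n$, or $\widetilde\Sp_{2n}(\RR)$, and let
$\omega$ be an oscillator representation of $S$. Let $\tau,\sigma$ be discrete
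series of $S$; in the metaplectic case, assume that $\sigma$ is genuine and
$\tau$ is not. Then
\[
 \int_S m_\tau(g)\,m_\sigma(g)\,m_\omega(g)\rd g\ \in\ \pi^{n/2}\,\Qb
\]
for all $\Qb$-rational matrix coefficients of $\tau$, of $\sigma$, and of the
Fock model of $\omega$.
\end{introtheorem}

To our knowledge, such statements were known only in special cases where the
integral can be evaluated, such as compact $H$ or small rank (see \cite{II}).
We do not treat complex places or models of higher corank, and we do not
descend from $\Qb$ to a number field.

Theorem \ref{A} is proved by an induction which alternates two operations. If
$\tau$ is induced, we lower the rank by a Rankin--Selberg integral of the kind
used in \cite{JSZ,LS}. We evaluate it through doubling integrals, following an
idea of Murase--Sugano \cite{MS} and Ginzburg--Piatetski-Shapiro--Rallis
\cite{GPSR}. If $\tau$ is a discrete series, we translate it towards a wall,
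where it becomes part of an induced representation. Translation functors were
applied to these branching problems by Harris--Kobayashi--Speh \cite{HKS} and
Kobayashi \cite{Ko}. The point here is that for a nonzero period the two
operations only stop at a pair of compact groups.

\section{Bessel pairs and gamma factors}

Let $\KK$ be $\RR$ or $\CC$, with its normalized absolute value $|\cdot|$, and
put $d:=[\KK:\RR]$. Let $V=V^+\oplus V^-$ be a Hermitian $\KK$-space with a
fixed orthogonal basis of vectors of norm $\pm1$. Let $G(V)$ be $\SO(V)$ if
$\KK=\RR$ and $\oU(V)$ if $\KK=\CC$, and let $K_V$ be the stabilizer of $V^+$.
Put
\[
 r_V:=\rk G(V),\qquad \delta_V:=r_V-\rk K_V,\qquad
 \kappa_V:=\tfrac12(\dim V+d-3).
\]
Thus $G=G(V)$ and $H=G(V')$, where $V=V'\oplus\KK e$ for a basis vector $e$.

If $\tau$ has infinitesimal character $(\lambda_1,\dots,\lambda_{r_V})$, let
$\Lambda_\tau$ be the multiset $\{\lambda_i\}$ when $\KK=\CC$, and
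$\{\pm\lambda_i\}$ when $\KK=\RR$. The factor $\Gamma(s,\tau)$ refers to the
standard $L$-factor, which for $\KK=\CC$ is that of the base change. It is the
same for $\tau$ and its contragredient $\tau^\vee$. Normalized parabolic
induction is denoted by $\rtimes$.

For numbers, $x\sim y$ means $x\in\kk^\times y$. For meromorphic functions of
$s$, it means that the ratio lies in $\kk(s)^\times$. For a compact group $S$
our measures give
\begin{equation}\label{vol}
 \vol(S)\sim\pi^{\rk S/2}.
\end{equation}
Put
\[
 \sG_\RR(s):=\Gamma(\tfrac s2),\qquad
 \sG_\CC(s):=\Gamma(\tfrac s2)\Gamma(\tfrac{s+1}2)=2^{1-s}\sqrt\pi\,\Gamma(s).
\]
Write $f^*(s_0)$ for the leading Laurent coefficient of $f$ at $s_0$. For
$b\in\kk$, the class of $\Gamma^*(b)$ under $\sim$ depends only on $b$ modulo
$\ZZ$.

If $\phi$ is a representation of the real Weil group and
$\Gamma(s,\phi)=\prod_b\Gamma(\frac{s+b}2)$, we call the multiset of the $b$
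modulo $2\ZZ$ the \emph{type} of $\phi$. The type of
$\sgn^\epsilon|\cdot|^t$ is $\{t+\epsilon\}$, and that of
$\Ind(z^a\bar z^{a'})$ is $\{a,a+1\}$. The numbers $e^{\pi ib}$ are therefore
the eigenvalues of $e^{\pi i\lambda}\phi(j)$, where
$\phi(z)=z^\lambda\bar z^{\lambda'}$ on $\CC^\times$. Hence the types of tensor
products and of symmetric and exterior squares are determined by the types of
the factors.

\begin{lem}\label{omega}
\begin{enumerate}
\item If $\KK=\RR$, the class of $\Omega(\tau,\sigma)$ depends on $\tau$ only
through the type of its standard parameter.
\item For both $\KK$, this class is constant as $\tau$ runs over the discrete
series and their limits.
\item Let $\sigma$ be a discrete series. Let $\tau$ be tempered with
$\Lambda_\tau\subset\kappa_V+\ZZ$, and with regular infinitesimal character if
$\KK=\RR$. Then $\Omega(\tau,\sigma)\sim\pi^{r_{V'}/2}$.
\end{enumerate}
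\end{lem}

\begin{proof}
Part (1) was just explained. The parameter of a discrete series or limit is
built from the characters $(z/\bar z)^{\lambda_i}$ with
$\lambda_i\in\kappa_V+\ZZ$. The factor $\Gamma(1,\tau,\Ad)$ then consists of
$\Gamma(1)^{r_V}$ and, for each positive root, one value of $\sG_\CC$ at a
positive integer. This gives (2).

In (3), the numerator consists of $2r_Vr_{V'}/d$ values of $\sG_\CC$ at positive
integers, each $\sim\sqrt\pi$. This number exceeds the number of positive roots
of $G\times H$ by $r_{V'}$. If $\tau$ is not a discrete series or limit, then
$\KK=\RR$, $\delta_V=1$, and $\tau$ is induced from a quadratic character and a
discrete series. In that case one factor $\Gamma(1)$ becomes $\Gamma(\frac12)$,
which cancels $\pi^{\delta_V/2}$.
\end{proof}

In particular, Theorem \ref{A} implies Corollary \ref{B}.

\section{Preliminaries}

\subsection{Rational structures}

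A representation induced from data defined over $\kk$ has a $\kk$-form, namely
the regular functions on $K$ defined over $\kk$. A simple Harish-Chandra module
over $\kk$ stays simple over $\CC$. By the subrepresentation theorem, an
irreducible $\tau$ with $\Lambda_\tau\subset\kk$ therefore has a $\kk$-form
$\tau_\kk$, unique up to a scalar. The $\kk$-rational coefficients of a
representation with a $\kk$-form are the $\kk$-linear combinations of the
functions $\la\tau(g)v,v^\vee\ra$ with $v\in\tau_\kk$ and
$v^\vee\in\tau^\vee_\kk$.

It suffices to prove Theorem \ref{A} for the smallest admissible $\kk$, which
is countable. We call a pair $(\tau,\sigma)$ \emph{algebraic} if its conclusion
holds. We use this word also for induced representations, defining $\Omega$ by
the induced parameter. For a unitarily induced representation, it is equivalent
to algebraicity for all irreducible summands.

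\subsection{Families}

In Cartan coordinates $t_i$ on $H$, the product of the Harish-Chandra functions
$\Xi_G$, $\Xi_H$ and the Haar density is at most $e^{-\frac12\sum|t_i|}$ times a
polynomial. So for tempered $\tau,\sigma$ the integral
\[
 \mathcal I_{\tau,\sigma}(v\otimes w,v^\vee\otimes w^\vee):=
 \int_H\la\tau(h)v,v^\vee\ra\la\sigma(h)w,w^\vee\ra\rd h
\]
converges. It is continuous on smooth vectors and $H$-invariant in each of its
two variables (\cite{II,BP}).

Now let $\KK=\RR$. Replace one of $\tau,\sigma$ by a family
$\xi|\det|^z\rtimes\rho$, where $\xi$ is a tempered representation of
$\GL_1(\RR)$ or $\GL_2(\RR)$, $\rho$ is tempered, and both are defined over the
countable field $\kk$. Fix $\kk$-rational vectors in the compact picture. By
the same estimate, their integral $J(z)$ is holomorphic in the strip
$|\RE z|<\frac12$. The corresponding factor $\Omega_z$ is holomorphic and
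nonzero there.

\begin{lem}\label{family}
Suppose that the pair is algebraic for uncountably many $z$ in the strip. Then
$J(z)/\Omega_z$ is algebraic over the function field $\kk(z)$, and the pair is
algebraic for every $z$ in the strip.
\end{lem}

\begin{proof}
At each of the given points, some nonzero $A\in\kk[z,y]$ vanishes at
$(z,J(z)/\Omega_z)$. One $A$ serves for uncountably many points, and so the
relation holds identically. The Laurent coefficients at $z_0$ of a function
algebraic over $\kk(z)$ are algebraic over $\kk(z_0)$.
\end{proof}

\subsection{Berezin kernels}

Let $\pr^+$ be the projection of $V$ onto $V^+$, and put
\[
 c_V(g):=\bigl|\det\nolimits_\RR(\pr^+\circ g|_{V^+})\bigr|,\qquad g\in G(V).
\]
This function is $K_V$-bi-invariant, and equals $\prod_j(\cosh t_j)^d$ in Cartan
coordinates. Let $\mathcal O_\kk(G(V))$ be the algebra of polynomials over $\kk$
in the real and imaginary parts of the matrix entries. For an irreducible
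representation $\rho$ of $G(V)$ with $\Lambda_\rho\subset\kk$, put
\[
 \gamma(u,\rho):=\vol(K_V)\,\frac{\Gamma(u-\kappa_V,\rho)}{\sG_\CC(u)^{r_V}}.
\]
Note that $\gamma(u+2,\rho)\sim\gamma(u,\rho)$.

\begin{lem}\label{berezin}
Let $m$ be a $\kk$-rational coefficient of $\rho$, and let
$R\in\mathcal O_\kk(G(V))$. For $\RE u\gg0$,
\[
 \int_{G(V)}c_V(g)^{-u}R(g)\,m(g)\rd g\ \in\ \gamma(u,\rho)\,\kk(u).
\]
This function of $u$ is nonzero for suitable $m$ and $R$.
\end{lem}

\begin{proof}
Let $p$ be the split rank, so that a minimal Levi subgroup is
$(\KK^\times)^p\times G(V_0)$ with $V_0$ definite. Let $\varphi_\nu$ be the
spherical function attached to $|\cdot|^{\nu_1},\dots,|\cdot|^{\nu_p}$. The
spherical transform of the Berezin kernel is (\cite{Ne,UU})
\begin{equation}\label{sph}
 \int c_V^{-u}\varphi_\nu\rd g=C_V\prod_{j=1}^p
 \frac{\sG_\KK(u-\kappa_V+\nu_j)\,\sG_\KK(u-\kappa_V-\nu_j)}{\sG_\CC(u-j+1)^d},
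\end{equation}
with $C_V$ independent of $u$ and $\nu$. As $u\to+\infty$, Laplace's method
shows that the left side is asymptotic to an algebraic multiple of
$\vol(K_V)u^{-\dim(G(V)/K_V)/2}$. Stirling's formula then gives
$C_V\sim\vol(K_V)$. Laplace's method also shows that the integral of the lemma
is nonzero when $\int_{K_V}Rm\ne0$, which proves the last assertion.

Embed $\rho$ in a principal series $I_{\nu^0}$, where
\[
 I_\nu:=\chi_1|\cdot|^{\nu_1}\times\dots\times\chi_p|\cdot|^{\nu_p}\rtimes\rho_0,
\]
the $\chi_j$ are algebraic characters of the real group $\KK^\times$, and
$\nu^0\in\kk^p$. All constituents of a principal series have the same standard
$\gamma$-factor (\cite{LR}). Its zeros far to the left determine the type, so
$\Gamma(s,\rho)\sim\Gamma(s,I_{\nu^0})$. Extend $m$ to a coefficient $m_\nu$ of
$I_\nu$ by fixing the vectors in the compact picture.

Write $R$ as a coefficient of an algebraic representation $F$. Then
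$I_\nu\otimes F$ has a filtration by principal series, indexed by the restricted
weights of $F$. For generic $\nu$ the Casimir operator separates distinct
restricted weights. So the filtration splits, with projections rational in
$\nu$. Averaging over $K_V\times K_V$ kills the nonspherical summands, and turns
$Rm_\nu$ into a finite sum
\[
 \sum_\beta a_\beta(\nu)\,\varphi_{\nu+\beta},\qquad a_\beta\in\kk(\nu).
\]
Here each $|\cdot|^{\beta_j}$ is an algebraic character, that is,
$\beta_j\in\frac2d\ZZ$. The compact factor $\rho_0$ contributes
$\sG_\CC(u)^{r_V-dp}$ to $\Gamma(u-\kappa_V,I_\nu)$, up to $\sim$. Hence
\eqref{sph} gives
\[
 \int c_V^{-u}Rm_\nu\rd g=\gamma(u,I_\nu)\,a(u,\nu),\qquad a\in\kk(u,\nu).
\]
For $\RE u\gg0$ and $\nu$ near $\nu^0$, both the integral and
$\gamma(u,I_\nu)^{-1}$ are holomorphic. Thus $a$ is regular at $(u,\nu^0)$, and
$a(u,\nu^0)\in\kk(u)$.
\end{proof}

\section{Reduction to the compact case}

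If $H$ is trivial, that is, if $\dim V\le3-d$, then $\Omega(\tau,\sigma)\sim1$
and Theorem \ref{A} is clear. Assume from now on that $\dim V>3-d$. If $V$ is
indefinite, choose a basis vector $e'\in V'$ with
$\la e',e'\ra=-\la e,e\ra$, and write $V'=V''\oplus\KK e'$. The stabilizer of
the line $\KK(e+e')$ has Levi subgroup $\KK^\times\times G(V'')$. The next two
propositions are proved in Sections \ref{s5} and \ref{s6}.

\begin{proposition}\label{peel}
Let $\chi$ be a unitary character of $\KK^\times$, and let $\sigma,\tau_0$ be
irreducible tempered representations of $G(V')$ and $G(V'')$. If
$(\sigma,\tau_0)$ is algebraic, then so is $(\chi\rtimes\tau_0,\sigma)$.
\end{proposition}

\begin{proposition}\label{half}
Let $\KK=\RR$ and $\dim V$ be odd. Assume Theorem \ref{A} for all tempered
representations of $G$ outside the discrete series. If $\tau$ is a discrete
series with $\frac12\in\Lambda_\tau$, and $0\notin\Lambda_\sigma$, then
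$(\tau,\sigma)$ is algebraic.
\end{proposition}

We also need a translation identity. Let $E$ be the standard complex
representation of $G$, and let $e^*\in E^*$ be the $H$-fixed coordinate dual to
$e$. Normalize the Casimir operator $\mathcal C$ to have eigenvalue
$\sum\lambda_i^2$ up to an additive constant. For $\tau$ with an infinitesimal
character $\lambda$, put
$X:=\frac12(\mathcal C_{\tau\otimes E}-\mathcal C_\tau-1)$. For a weight
$\epsilon$ of $E$, the eigenvalue of $X$ at the infinitesimal character
$\lambda+\epsilon$ is $\la\lambda,\epsilon\ra$ if $\epsilon\neq0$, and
$-\frac12$ if $\epsilon=0$. Put
\[
 P_\tau(t):=\prod_{a\in\Lambda_\tau}(t-a),\qquad
 N_\sigma(t):=\prod_{\mu\in\Lambda_\sigma}(t+\tfrac12+\mu),
\]
with one modification when $\KK=\RR$: multiply $P_\tau$ by $t+\frac12$ if
$\dim V$ is odd, and multiply $N_\sigma$ by $t$ if $\dim V$ is even. Let
$N(t)\in\mathrm Z(\fh)[t]$ be the element acting on each $\sigma^\vee$ by
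$N_\sigma(t)$. Then
\begin{equation}\label{capelli}
 P_\tau(X)=0,\qquad e^*\bigl(Q_t(v\otimes e)\bigr)=N(t)v,\qquad
 \text{where }Q_t:=\frac{P_\tau(t)-P_\tau(X)}{t-X}.
\end{equation}
For finite dimensional $\tau$, these are the characteristic identity and the
classical formula for the reduced Wigner coefficients of $E$ (\cite{Go}). They
amount to identities in $\oU(\fg)$, so they hold for every $\tau$.

For a root $a$ of $P_\tau$, let $\tau^a\subset\tau\otimes E$ be the image of
$Q_a$. It lies in the $a$-eigenspace of $X$. If $a$ is a simple root, it is the
whole generalized eigenspace.

\begin{lem}\label{translate}
Let $m(g)=\la\tau(g)v,v^\vee\ra$ with $v,v^\vee$ rational over $\kk$. Then
\[
 m^a(g):=\la g\,Q_a(v\otimes e),\,v^\vee\otimes e^*\ra
\]
is a $\kk$-rational coefficient of $\tau^a$, and
$m^a(h)=\la\tau(h)N(a)v,v^\vee\ra$ for $h\in H$. If $\tau$ is tempered, or
belongs to a family as in Lemma \ref{family} with $|\RE z|<\frac12$, then
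\[
 \int_Hm^a\,m_\sigma\rd h=N_\sigma(a)\int_Hm\,m_\sigma\rd h .
\]
\end{lem}

\begin{proof}
The first formula follows from \eqref{capelli}, since $H$ fixes $e^*$. The
second follows from the $\fh$-invariance of $\mathcal I_{\tau,\sigma}$.
\end{proof}

We now prove Theorem \ref{A} by induction on $\dim V$. An irreducible tempered
$\tau$ is either a discrete series, or a summand of a representation unitarily
induced as in one of the first two steps.

\smallskip
\emph{Step 1: $\tau\subset\chi\rtimes\tau_0$.} This case follows from
Proposition \ref{peel} and the induction hypothesis.

\smallskip
\emph{Step 2: $\KK=\RR$ and $\tau\subset\tau_{k,z}:=D_k|\det|^z\rtimes\tau_0$.}
Here $D_k$ ($k\geq1$) is the discrete series of $\GL_2(\RR)$ with infinitesimal
character $(\frac k2,-\frac k2)$, and $D_0:=1\times\sgn$. We show by induction
on $k$ that $(\tau_{k,z},\sigma)$ is algebraic for $|\RE z|<\frac12$. For $k=0$
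this follows from Step 1 and Lemma \ref{family}.

Let $k\geq1$. Take $z$ with $\RE z=\frac14$, transcendental over the field of
definition of $\tau_0$ and $\sigma$. Then $a:=-z-\frac k2$ is a simple root of
$P_{\tau_{k,z}}$, and $N_\sigma(a)\ne0$. Filter $E$ under the inducing parabolic
subgroup, and use
\[
 D_k\otimes(\CC^2)^*=D_{k+1}|\det|^{-1/2}\oplus D_{k-1}|\det|^{-1/2}.
\]
This gives $(\tau_{k,z})^a\cong\tau_{k-1,z-1/2}$, whose parameter has the same
type as that of $\tau_{k,z}$. By Lemmas \ref{translate} and \ref{omega}(1), the
pair $(\tau_{k,z},\sigma)$ is algebraic for these uncountably many $z$. Lemma
\ref{family} completes the induction.

\smallskip
\emph{Step 3: $\tau$ is a discrete series with a free gap.} Put $r:=r_V$. Let
$a_1<\dots<a_r$ be the numbers $\lambda_i$ if $\KK=\CC$, and the numbers
$-|\lambda_i|$ if $\KK=\RR$. The \emph{gaps} of $\tau$ are the sets
\[
 \{a_i+\tfrac12,\ a_i+\tfrac32,\ \dots,\ a_{i+1}-\tfrac12\},\qquad 1\le i<r.
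\]
If $\KK=\RR$ and $\dim V$ is odd, there is also an $r$-th gap
$\{a_r+\frac12,\dots,0\}$. In all cases there are $r_{V'}$ gaps. A gap is
\emph{free} if it does not meet $-\Lambda_\sigma$.

Suppose that the $i$-th gap is free. If $i=r$ and $a_r=-\frac12$, Proposition
\ref{half} applies, by Steps 1 and 2. Otherwise $a_i$ is a simple root of
$P_\tau$ and $N_\sigma(a_i)\neq0$. Replacing $a_i$ by $a_i+1$ keeps the
Harish-Chandra parameter in the same closed chamber. By the translation
principle (\cite[Chapters 7, 8]{Vo}), $\tau^{a_i}$ is the discrete series or
limit of discrete series with this new parameter. By Lemmas \ref{translate} and
\ref{omega}(2), it suffices to treat $\tau^{a_i}$. If it is a limit, then it is
zero or covered by Steps 1 and 2. If it is a discrete series, then its $i$-th
gap is free and shorter, and we repeat the argument.

\smallskip
\emph{Step 4: $\tau$ is a discrete series with no free gap.} Then each gap
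contains exactly one coordinate of the infinitesimal character of
$\sigma^\vee$, taken up to sign if $\KK=\RR$. So that infinitesimal character is
regular and integral, and it interlaces the one of $\tau$. Since $\sigma$ is
tempered, there are two possibilities.

The first is that $\KK=\RR$, $\dim V$ is odd, and
$\sigma\subset\chi\rtimes\sigma_0$ with $\chi^2=1$. For nonzero imaginary $z$,
the $r$-th gap is free with respect to $\chi|\cdot|^z\rtimes\sigma_0$. We
conclude by Step 3 and Lemma \ref{family}.

The second is that $\sigma$ is a discrete series. Consider the pairs
$G(V_1'\oplus\KK e)\supset G(V_1')$, where $V_1'$ has the same dimension as $V'$
and, if $\KK=\RR$, the same discriminant. Among all their representations with
the Langlands parameters of $(\tau,\sigma)$, exactly one has a nonzero
continuous invariant functional (\cite{BP} for unitary groups, \cite{Luo} for
orthogonal groups). The definite pair is among them. Indeed, if $\KK=\RR$, the
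number of basis vectors of sign opposite to $e$ is even, because both $G$ and
$H$ have discrete series. By interlacing and the classical branching law, the
definite pair carries the functional. Hence $\mathcal I_{\tau,\sigma}=0$ unless
$V$ is definite. If $V$ is definite, the integral lies in $\kk\vol(H)$, and
$\vol(H)\sim\Omega(\tau,\sigma)$ by \eqref{vol} and Lemma \ref{omega}(3).
Theorem \ref{A} follows.

\section{Proof of Proposition \ref{peel}}\label{s5}

Changing the sign of the form, we may assume that $e\in V^-$ and $e'\in V^+$.
Put $x:=e+e'$ and $G'':=G(V'')$. Let $P=(\KK^\times\times G'')U$ be the
stabilizer of $\KK x$, where $a\in\KK^\times$ multiplies $x$ by $a$. We mark the
invariants $r,\delta,\kappa$ of $V'$ and $V''$ by primes. Write
$\chi=\chi_0|\cdot|^{s_0}$, with $\chi_0$ algebraic and $s_0\in\kk$, and put
\[
 u:=s+s_0+\kappa,\qquad u^\vee:=s-s_0+\kappa .
\]
Realize $\tau_s:=\chi|\cdot|^s\rtimes\tau_0$ on the functions on $G$ with
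\[
 f(gnam)=\chi_0(a)^{-1}|a|^{-u}\,\tau_0(m)^{-1}f(g),\qquad
 n\in U,\ a\in\KK^\times,\ m\in G''.
\]
Let $\mathcal E$ be the $\kk$-form of the compact picture, and let $f_s$ be the
extension of $f\in\mathcal E$ to $G$. Put $\tau:=\chi\rtimes\tau_0$.

We first express $f_s$ by Berezin kernels. The subspace
$Y:=(V'')^+\oplus\KK x$ is positive semidefinite and has the dimension of
$V^+$. Therefore
\[
 C(g):=\bigl|\det\nolimits_\RR(\pr^+\circ g|_Y)\bigr|,\qquad g\in G,
\]
normalized by $C(1)=1$, is positive. It is left $K$-invariant, its square is a
polynomial, and
\begin{equation}\label{Cres}
 C(gna)=|a|\,C(g),\qquad C|_H=c_{V'},\qquad C|_{G''}=c_{V''}.
\end{equation}
Let $\mathcal F$ be the $\kk(s)$-span of the families $F_s=C^{-u-2l}R$, where
$l\geq0$ is an integer and $R\in\mathcal O_\kk(G)$ satisfies
$R(gna)=\chi_0(a)^{-1}|a|^{2l}R(g)$. This is a $(\fg,K)$-module under left
translation. For $F\in\mathcal F$, $v\in(\tau_0)_\kk$ and $\RE s\gg0$, define a
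vector of $\tau_s$ by
\[
 T(F\otimes v)(g):=\int_{G''}F_s(gm)\,\tau_0(m)v\rd m .
\]

\begin{lem}\label{onto}
The map $\gamma(u,\tau_0)^{-1}T$ takes $\mathcal F\otimes_\kk(\tau_0)_\kk$ onto
$\kk(s)\otimes_\kk\mathcal E$.
\end{lem}

\begin{proof}
For $k\in K$ we have $F_s(km)=c_{V''}(m)^{-u-2l}R(km)$. So by Lemma
\ref{berezin} the image is contained in $\kk(s)\otimes\mathcal E$, and it is a
$(\fg,K)$-submodule.

Put $x':=e'-e$, and consider the functions $\la gx,x'\ra$ and
$\la g(x\wedge v_1),x'\wedge v_2\ra$, for basis vectors $v_1,v_2$ of $V''$. They
are right $U$-invariant of weight $a$. On $G''$ they restrict to a nonzero
constant and to nonzero multiples of the matrix entries. Taking products of
these functions and their conjugates, we see that every monomial on $G''$ is the
restriction of some $R$ as above. By the last assertion of Lemma \ref{berezin},
the image is nonzero.

The representation $\tau_s$ is irreducible for almost all $s$ (\cite{SV}), and
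hence for some $s$ transcendental over $\kk$. So $\kk(s)\otimes\mathcal E$ is
simple, and the lemma follows.
\end{proof}

Let $f,f^\vee$ be rational vectors of $\tau$ and of
$\tau^\vee=\chi^{-1}\rtimes\tau_0^\vee$, and let $f^\vee_s$ be the extension of
$f^\vee$ to $\chi^{-1}|\cdot|^s\rtimes\tau_0^\vee$. Let $w,w^\vee$ be rational
vectors of $\sigma,\sigma^\vee$. Put
\[
 Z(s):=\iint_{(H/G'')^2}\mathcal I_{\sigma,\tau_0}
 \bigl(g_1^{-1}w\otimes f_s(g_1),\ g_2^{-1}w^\vee\otimes f_s^\vee(g_2)\bigr)
 \rd g_1\rd g_2 .
\]
The orbit $H/G''$ is open and of full measure in $G/P$. The rational pairing
between $\tau$ and $\tau^\vee$ is the average over $K$. Comparing densities at
the base point, we see that it is
\[
 \la f,f^\vee\ra=b\int_{H/G''}\la f(g),f^\vee(g)\ra\rd g,\qquad
 b\sim\vol(K/K\cap P)^{-1}\sim\pi^{(\delta-\delta''-1)/2}.
\]
Insert this into $\mathcal I_{\tau,\sigma}$ and substitute $h=g_2mg_1^{-1}$, as
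in \cite{BP}. We obtain
\begin{equation}\label{unfold}
 \mathcal I_{\tau,\sigma}(f\otimes w,f^\vee\otimes w^\vee)=b\,Z(0).
\end{equation}
The triple integral converges absolutely, since the temperedness of $\tau_0$
gives
\[
 \int_{H/G''}|\la f(h^{-1}g),f^\vee(g)\ra|\rd g\ll\Xi_G(h).
\]
Moreover $f_s(g)=(\|gx\|/\|x\|)^{-ds}f_0(g)$ for the Euclidean norm, and
$\|gx\|\geq\|x\|$ for $g\in H$. Hence $Z(s)$ is continuous for $\RE s\geq0$ and
holomorphic for $\RE s>0$.

Let $\RE s\gg0$. For every continuous $G''$-invariant functional $\ell$ on
$\sigma\widehat\otimes\tau_0$, moderate growth allows us to unfold
\[
 \int_{H/G''}\ell\bigl(g^{-1}w\otimes T(F\otimes v)(g)\bigr)\rd g
 =\ell(w_F\otimes v),\qquad w_F:=\int_HF_s(g)\,g^{-1}w\rd g .
\]
By \eqref{Cres} and Lemma \ref{berezin},
$w_F\in\gamma(u,\sigma)\,\kk(s)\otimes\sigma_\kk$. Apply this and Lemma
\ref{onto} in both variables. Since $(\sigma,\tau_0)$ is algebraic, we get
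\[
 Z(s)\in\frac{\gamma(u,\sigma)\,\gamma(u^\vee,\sigma)}
 {\gamma(u,\tau_0)\,\gamma(u^\vee,\tau_0)}\;\kk(s)\;\Omega(\sigma,\tau_0).
\]
This persists for $\RE s>0$. Let $s\to0$, and use $\kappa-\kappa'=\frac12$,
$\kappa-\kappa''=1$, \eqref{vol}, and the duplication formula for $\sG_\CC$. We
find that $bZ(0)$ lies in
\begin{equation}\label{result}
 \kk\cdot\pi^{(\delta-2\delta'+\delta''-1)/2}\,\Omega(\sigma,\tau_0)
 \prod_\pm\frac{\Gamma(\frac12,\chi^{\pm1}\times\sigma)}
 {\Gamma(1,\chi^{\pm1}\times\tau_0)\,\Gamma^*(\kappa\pm s_0)^{r'-r''}} .
\end{equation}
On the other hand, decomposing the parameter of $\tau$ gives
\begin{align*}
 \Gamma(\tfrac12,\tau\times\sigma)&\sim\Gamma(\tfrac12,\sigma\times\tau_0)
   \prod_\pm\Gamma(\tfrac12,\chi^{\pm1}\times\sigma),\\
 \Gamma(1,\tau,\Ad)&\sim\sG_\KK(1)\,\Gamma(1,\tau_0,\Ad)
   \prod_\pm\Gamma(1,\chi^{\pm1}\times\tau_0)\,\Gamma^*(\kappa\pm s_0)^{r'-r''}.
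\end{align*}
The last factors come from the characters
$\chi^{\pm1}|_{\RR^\times}\sgn^{\dim V}$ if $\KK=\CC$, and from $\chi^{\pm2}$ if
$\KK=\RR$ and $\dim V$ is odd. In the remaining case $r'=r''$. Since
$\sG_\KK(1)=\sqrt\pi$, the set \eqref{result} is $\kk\cdot\Omega(\tau,\sigma)$.
In view of \eqref{unfold}, Proposition \ref{peel} is proved.

\section{Proof of Proposition \ref{half}}\label{s6}

Let $\lambda$ be the Harish-Chandra parameter of $\tau$, with
$\lambda_1>\dots>\lambda_r=\frac12$, and let $\Theta$ be the coherent family of
characters through $\tau$. The short root $\epsilon_r$ is simple, and its
reflection sends $\lambda$ to $\lambda-\epsilon_r$. Our hypothesis says that
$N_\sigma(-\frac12)\neq0$. We use two consequences of the Hecht--Schmid
identities (\cite[Chapter 8]{Vo}, \cite{SV}):
\begin{itemize}
\item if $\epsilon_r$ is compact, then
$\Theta(\lambda)+\Theta(\lambda-\epsilon_r)=0$;
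\item if $\epsilon_r$ is noncompact, then $\tau$ is a composition factor of
$I_{1/2}$, where $I_z:=\chi|\cdot|^z\rtimes\tau_0$ for a character $\chi$ with
$\chi^2=1$ and a discrete series $\tau_0$.
\end{itemize}

The generalized eigenspace of $X$ on $\tau\otimes E$ for $-\frac12$ has
character $\Theta(\lambda)+\Theta(\lambda-\epsilon_r)$. In the first case
$\tau^{-1/2}$ is therefore zero, and Lemma \ref{translate} shows that
$\mathcal I_{\tau,\sigma}=0$.

In the second case, we may assume that $m_\tau(g)=\la I_{1/2}(g)v,v^\vee\ra$,
with $v,v^\vee$ rational vectors in the compact picture. The point $z=\frac12$
lies on the boundary of the strip of convergence. To get past it, consider
\[
 m_z(h):=\la I_z(h)\,I_z(N(-z))\,v,\,v^\vee\ra,\qquad h\in H .
\]
For fixed $h$ this is entire in $z$, and of polynomial growth in vertical
strips. For $\RE z=0$, the representation $I_z$ is tempered, so
\begin{equation}\label{bound}
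 |m_z(h)|\le A(1+|z|)^A\,\Xi_G(h)
\end{equation}
for a constant $A$.

The quotient $E/x^\perp$ of $E|_P$ induces a surjection
\[
 I_z\otimes E\longrightarrow I'_{z-1}:=\chi\sgn|\cdot|^{z-1}\rtimes\tau_0,
\]
which in the compact picture does not depend on $z$. For generic $z$, the number
$-z$ is not an eigenvalue of $X$ on the kernel. Hence $Q_{-z}$ vanishes on the
kernel, first for generic $z$ and then for all $z$. By Lemma \ref{translate},
$m_z$ is thus the restriction of a coefficient of $I'_{z-1}$. Its vectors lie in
fixed $K$-types and depend polynomially on $z$. So \eqref{bound} also holds for
$\RE z=1$. The maximum principle, applied to $e^{z^2}m_z(h)$, now gives
$m_z\ll\Xi_G$ locally uniformly for $0\le\RE z\le1$.

It follows that $J_1(z):=\int_Hm_z\,m_\sigma\rd h$ is holomorphic for
$-\frac12<\RE z<1$. For $|\RE z|<\frac12$ it equals $N_\sigma(-z)J(z)$, in the
notation of Lemma \ref{family}. By hypothesis $(I_z,\sigma)$ is algebraic for
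imaginary $z$. By that lemma, the meromorphic function $J_1(z)/\Omega_z$ is
algebraic over $\kk(z)$. Therefore $J_1(\frac12)$ is a $\kk$-multiple of the
leading coefficient of $\Omega_z$ at $z=\frac12$. The parameters of $I_{1/2}$
and $\tau$ have the same type, so this coefficient is
$\sim\Omega(\tau,\sigma)$. Finally, Lemma \ref{translate} applied to $\tau$
gives
\[
 J_1(\tfrac12)=N_\sigma(-\tfrac12)\int_Hm_\tau\,m_\sigma\rd h .
\]
This proves Proposition \ref{half}.

\section{Proof of Theorem \ref{C}}

We use the see-saw by which Gan--Ichino \cite{GI} compare Fourier--Jacobi and
Bessel models. For a Hermitian space $V$, let $\omega_V$ be the unitary
oscillator representation of $G(V)\times S$. Here $\KK=\CC$ if $S$ is unitary,
and $\KK=\RR$ if $S$ is metaplectic. We take $V'$ of dimension $n$ in the first
case and $2n+1$ in the second, and put $V=V'\oplus\KK e$. The sign of $e$ and
the splittings are chosen so that $\omega_V=\omega_{V'}\otimes\omega$ on
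$G(V')\times S$. These representations are tempered under $G(V')$ and under $S$.
We need the following facts (\cite{Li,AB,Pa}).
\begin{enumerate}
\item For some $V'$ and some discrete series $\sigma'$ of $G(V')$, the
$(\sigma')^\vee$-isotypic subspace of $\omega_{V'}$ is
$(\sigma')^\vee\boxtimes\sigma$.
\item The $\tau^\vee$-isotypic subspace of $\omega_V$ is
$\tau'\boxtimes\tau^\vee$, where $\tau'$ is a finite, possibly empty, sum of
irreducible tempered representations as in Lemma \ref{omega}(3).
\end{enumerate}

A $K$-finite discrete series coefficient $m$ acts on every tempered unitary
representation by a bounded operator, which commutes with the commutant of the
group. Between $K$-finite vectors it is given by an absolutely convergent
integral (\cite{CHH}). We claim that for Fock vectors $\phi,\phi'$ defined over
$\Qb$, and $\Qb$-rational $m_{\sigma'}$ and $m_\tau$,
\begin{equation}\label{li}
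 \la\omega_{V'}(m_{\sigma'})\phi,\phi'\ra\in\pi^{n/2}\Qb,\qquad
 \la\omega_V(m_\tau)\phi,\phi'\ra\in\pi^{n/2}\Qb .
\end{equation}
On each group in question, such a Fock coefficient has the form $c^{-j}R$, where
$c$ is the Berezin kernel, $j\in\ZZ$, and $R$ is a polynomial over $\Qb$. For a
discrete series $\rho$ of a unitary or orthogonal group of rank $n$, we have
$\gamma(u,\rho)\sim\pi^{n/2}$. So \eqref{li} follows from Lemma \ref{berezin} by
letting $u$ decrease to $j$.

On $\Sp_{2n}(\RR)$, take $c=\prod\cosh t_i$. The proof of Lemma \ref{berezin}
applies, with the product in \eqref{sph} replaced by (\cite{UU})
\[
 \prod_{i=1}^n\frac{\sG_\RR(u-n+\nu_i)\,\sG_\RR(u-n-\nu_i)}{\sG_\RR(u-i+1)^2}.
\]
The type $\{\pm\nu_i\}\cup\{0\}$ of a discrete series consists of $\{n\}$ and
$n$ copies of $\{0,1\}$. Hence this product is a rational function of $u$, and
\eqref{li} follows in this case too.

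By (1) and \eqref{li}, the functions
\[
 g\mapsto\pi^{-n/2}\la\omega_{V'}(g)\,\omega_{V'}(m_{\sigma'})\phi,\phi'\ra
\]
are $\Qb$-rational coefficients of $\sigma$. Their span is a nonzero
sub-bimodule of the simple bimodule of all such coefficients. So we may assume
that $m_\sigma$ is one of them. We may also assume that
$m_\omega(g)=\la\omega(g)\phi_0,\phi_0'\ra$ with $\phi_0,\phi_0'$ rational. Put
$\Phi:=\phi\otimes\phi_0$ and $\Phi':=\phi'\otimes\phi_0'$. Since
$\omega_V(m_\tau)$ and $\omega_V(m_{\sigma'})$ commute,
\[
 \int_Sm_\tau m_\sigma m_\omega\rd g
 =\pi^{-n/2}\la\omega_V(m_\tau)\,\omega_V(m_{\sigma'})\Phi,\Phi'\ra
 =\int_{G(V')}m'(h)\,m_{\sigma'}(h)\rd h,
\]
where $m'(h):=\pi^{-n/2}\la\omega_V(h)\,\omega_V(m_\tau)\Phi,\Phi'\ra$ for
$h\in G(V)$. By (2) and \eqref{li}, $m'$ is a $\Qb$-rational coefficient of
$\tau'$. Theorem \ref{A} and Lemma \ref{omega}(3) show that the last integral
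lies in $\pi^{n/2}\Qb$. This proves Theorem \ref{C}.

\end{document}
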